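\documentclass[11pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Smoothing Alexandrov spaces in dimension four]{Smoothing almost Euclidean Alexandrov spaces in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
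\begin{abstract}
We prove that a compact four-dimensional Alexandrov space with curvature at least $\kappa$ is a noncollapsed limit of smooth Riemannian metrics with sectional curvature at least $\kappa-o(1)$, provided that its tangent cones are sufficiently close to Euclidean space. Nothing is assumed about the size or structure of the singular set, which may be dense. Ricci flow does not preserve lower sectional curvature bounds in this dimension. We control the loss by the Gauss--Bonnet formula, and then remove it using graphs of almost convex functions. In every dimension, we show that the Ricci flow from such a space satisfies the curvature bound in an integral sense, with a power rate.
\end{abstract}
\maketitle

\section{Introduction}

One of the first questions about a weak lower curvature bound is whether the spaces that satisfy it are limits of smooth ones. For scalar curvature, Burkhardt-Guim \cite{BG} obtained a positive answer for metrics on $\R^n$ that are $L^\infty$-close to the Euclidean metric and smooth outside a set of Minkowski codimension greater than two. Cecchini -- Frenck -- Zeidler \cite{CFZ} showed that the closeness assumption cannot be dropped.

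The question goes back to Alexandrov spaces with curvature bounded below. Such a space is called \emph{smoothable} if it is a Gromov--Hausdorff limit of Riemannian manifolds of the same dimension with a uniform lower sectional curvature bound. Singularities that are far from Euclidean can obstruct smoothing (\cite{PWZ}, \cite{Ka}). In the positive direction, Petrunin's smoothing conjecture for nonnegatively curved polyhedral spaces was proved in dimension three by Lebedeva -- Matveev -- Petrunin -- Shevchishin \cite{LMPS}, and recently in all dimensions by Bamler -- Cabezas-Rivas \cite{BC}. Both proofs use Ricci flow. Polyhedral spaces are special in this respect, because their curvature is nonnegative in the stronger sense of curvature operators, which the flow preserves. A general Alexandrov space has only a sectional curvature bound, and already in dimension four the flow does not preserve positive sectional curvature \cite{BK}.

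In this paper we solve the smoothing problem for almost Euclidean spaces of dimension four. Call an $n$-dimensional Alexandrov space \emph{$\delta$-regular} if each of its spaces of directions has volume greater than $\operatorname{vol}(\mathbb S^{n-1})-\delta$. Up to changing the constants, this means that the space is locally $(1+\delta)$-bilipschitz to $\R^n$. For small $\delta$ such a space has a canonical smooth structure \cite{KMS}. Our main result is:

\begin{theorem}\label{thm:main}
There is a universal constant $\delta>0$ with the following property.

Let $(X,d)$ be a compact, four-dimensional, $\delta$-regular Alexandrov space with curvature at least $\kappa\in\R$. Then there are smooth Riemannian metrics $g_i$ on $X$ such that
\begin{equation*}
\sec(g_i)\geq\kappa-\tfrac1i\qquad\text{and}\qquad d_{g_i}\xrightarrow[i\to\infty]{}d\ \text{ uniformly}.
\end{equation*}
\end{theorem}

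The space $X$ need not be smooth on any open set, and its singular set may be dense and of codimension two. The theorem applies in particular to all continuous Riemannian metrics on closed four-manifolds that satisfy Alexandrov's comparison. To our knowledge it is new even in that case. By rescaling the $g_i$ we obtain:

\begin{corollary}
If $\kappa>0$ in Theorem \ref{thm:main}, one can take $\sec(g_i)\geq\kappa$. Thus every closed four-manifold with a $\delta$-regular Alexandrov metric of curvature at least $1$ is homeomorphic to a smooth manifold of positive sectional curvature.
\end{corollary}

The first step of the proof works in all dimensions. We write $R$ for the scalar curvature and $k$ for the least sectional curvature at a point.

\begin{theorem}\label{thm:integral}
For each $n\geq3$ there are $\delta(n),\gamma(n)>0$ with the following property.

Let $X$ be a compact, $n$-dimensional, $\delta$-regular Alexandrov space with curvature at least $\kappa$, and let $g_t$ be the Ricci flow from $X$ given by Proposition \ref{prop:flow}. Then there is a constant $C_X$ such that, for all small $t>0$,
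\begin{equation*}
R(g_t)\geq-C_X,\qquad\int|\Rm|\,d\mu_t\leq C_X,\qquad\int(\kappa-k)_+\,d\mu_t\leq C_Xt^\gamma .
\end{equation*}
\end{theorem}

\begin{remark}
The metrics in Theorem \ref{thm:main} are not time slices of the flow. In dimension four, $\sec\geq0$ means that the curvature operator becomes nonnegative after adding a multiple $f*$ of the Hodge star. If $f$ solves $\partial_tf=\Delta f+Rf$, the only term that works against this condition under Ricci flow is $6f^2$, and the Gauss--Bonnet formula bounds $f$ in $L^2$. Up to milder errors, the loss of curvature at time $t$ is therefore bounded by a sum of bumps of radius $\sqrt t$ whose scale-invariant heights have a small \emph{sum}. We cancel each bump by adding a rounded cone of comparable angle deficit. All of these cones together change the metric very little.
\end{remark}

Our argument leaves the following questions open.

\begin{question}
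Does Theorem \ref{thm:main} hold in dimensions $n\geq5$?
\end{question}

\begin{question}
In Theorem \ref{thm:main}, can $\delta$-regularity be replaced by the assumption that $X$ is a closed topological manifold?
\end{question}

We borrow several ideas. As in \cite{BG}, we play a power decay of errors against the loss $t^{-C\varepsilon}$ that comes from a curvature bound $\varepsilon/t$. We use the heat kernel estimate of Bamler -- Cabezas-Rivas -- Wilking \cite{BCW}, and their way of tracking the negative part of the curvature. The modification by $f*$ is the Finsler--Thorpe trick \cite{Th}. Our bound for $f$ is a quantitative form of Milnor's observation that the Gauss--Bonnet integrand is nonnegative when $\sec\geq0$ (see \cite{Ch}). Convex functions and distance functions were evolved by the heat equation along Ricci flows in \cite{Ni} and \cite{DSS}; see also \cite{FLS}.

Section \ref{sec:prelim} collects the facts that we need about Alexandrov spaces, Ricci flow and heat kernels. In Section \ref{sec:one} we transfer the comparison geometry of $X$ to the flow and prove Theorem \ref{thm:integral}. In Section \ref{sec:two} we improve this to a pointwise bound in dimension four. In Section \ref{sec:three} we remove the remaining error and prove Theorem \ref{thm:main}. The flow is constructed in Appendix \ref{app}.

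\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a compact, $n$-dimensional, $\delta$-regular Alexandrov space with curvature at least $\kappa$, and $\mu$ is its Hausdorff measure. We scale $X$ up by a large factor, so that in particular $|\kappa|\leq1$. Balls $B(x,\rho)$ are taken with respect to $d$.

The letters $C,c,N$ denote positive constants depending only on $n$, which may change from line to line. The symbol $\lesssim$ allows a constant that also depends on $X$, and so does the threshold in the phrase ``for small $t$''. We will decrease a number $\varepsilon>0$ finitely many times, depending only on $n$. Its final value determines $\delta$.

\subsection{Almost Euclidean Alexandrov spaces}
A function $u$ is $\lambda$-concave if $u''\leq\lambda$ along unit speed geodesics. For $\rho\leq1$, the function $d(q,\cdot)$ can be modified inside $B(q,\rho/10)$ to a $1$-Lipschitz, $(C/\rho)$-concave function on $X$. We use the following facts, valid for small $\delta$.

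\begin{enumerate}
\item[(A1)] $X$ has a smooth structure in whose charts semiconcave functions are locally differences of convex functions. The distance $d$ and the measure $\mu$ are induced by a Riemannian metric $g_0$ of bounded variation, which is the metric differential of $d$ almost everywhere. There is a smooth metric $\bar g$ with $\|g_0-\bar g\|_{L^\infty}\leq\varepsilon'$, where $\varepsilon'=\varepsilon'(n,\delta)\to0$ as $\delta\to0$. See \cite{OS}, \cite{Pe}, \cite{KMS} and the summary in \cite[Section 2]{KS}.

\item[(A2)] There is a finite family $\cF$ of $1$-Lipschitz semiconcave functions such that
\[
d(x,y)\leq C\max_{u\in\cF}\big(u(x)-u(y)\big)\qquad\text{if }d(x,y)\leq1 .
\]
Indeed, cover $X$ by finitely many strained neighborhoods and take the modified distance functions from all the strainer points. Strainer maps are almost isometric \cite[Theorem 9.4]{BGP}, and the sum of the distances from two opposite strainer points has a small Lipschitz constant.

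\item[(A3)] The segment inequality \cite[Proposition 4.2]{ZZ}: for $F\geq0$, $\rho\leq1$ and geodesics $\gamma_{yz}$ from $y$ to $z$,
\[
\iint_{B(x,\rho)^2}\Big(\int_{\gamma_{yz}}F\Big)d\mu\,d\mu\leq C\rho^{n+1}\int_{B(x,2\rho)}F\,d\mu .
\]
It also holds globally, with a constant depending on a diameter bound.
\end{enumerate}

\subsection{Ricci flow from $X$}
Let $d_t$ and $\mu_t$ denote the distance and the volume measure of $g_t$. The following statement is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:flow}
If $\delta\leq\delta(n,\varepsilon)$ then, after scaling, there are a Ricci flow $(g_t)_{t\in(0,1]}$ on $X$, smooth for some smooth structure, and diffeomorphisms $\Phi_t$ from that structure to the one in \textup{(A1)}, such that:
\begin{enumerate}
\item[(a)] $|\nabla^j\Rm|\leq C_j\,\varepsilon\,t^{-1-j/2}$ for all $j\geq0$.
\item[(b)] $\Phi_t:(X,d_t)\to(X,d)$ is $(1+\varepsilon)$-bilipschitz, and $d(\Phi_t(x),x)\leq\sqrt t$. Balls of radius $\rho\leq10$ in either space have volume between $c\rho^n$ and $C\rho^n$.
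\item[(c)] If $e^{\zeta_t}$ is the pointwise bilipschitz constant of $d\Phi_t$, then $\int(\zeta_t+t|\Rm|)\,d\mu_t\lesssim t^{1/8}$.
\end{enumerate}
\end{proposition}

It follows that, for $s\leq t$,
\begin{equation}\label{eq:compare}
(s/t)^{C\varepsilon}g_t\leq g_s\leq(t/s)^{C\varepsilon}g_t,\qquad
\frac{d-2\sqrt t}{1+\varepsilon}\leq d_t\leq(1+\varepsilon)(d+2\sqrt t).
\end{equation}
By \cite{CGT}, the injectivity radius of $g_t$ is at least $c\sqrt{t/\varepsilon}$ for small $t$.

We differentiate tensors in time using the metric connection $\nabla_t$ (Uhlenbeck's trick). If $\partial_tw=\Delta w$, then $H=\nabla^2w$ satisfies
\begin{equation}\label{eq:hess}
\nabla_tH=\Delta H+2\Rm(H),\qquad \Rm(H)_{ij}=R_{ipjq}H_{pq},
\end{equation}
where $\Rm(g)=\Ric$. The Ricci tensor satisfies the same equation. Differential inequalities for eigenvalues are understood in the barrier sense, and hence also hold in the sense of distributions.

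\subsection{Heat kernel estimates}
Let $K$ and $G$ be the fundamental solutions of $\partial_t-\Delta$ and $\partial_t-\Delta-R$. We write $G_{t,s}[\varphi]=\int G(\cdot,t;y,s)\varphi(y)\,d\mu_s(y)$. We have $\int G(x,t;y,s)\,d\mu_t(x)=1$, and the maximum principle gives $K\geq(s/t)^{C\varepsilon}G$. By \cite[Proposition 3.1]{BCW}, the bound $|\Rm|\leq C/t$ and the lower volume bound for balls imply
\begin{equation}\label{eq:gauss}
G(x,t;y,s)\leq\frac{C}{(t-s)^{n/2}}\exp\left(-\frac{d_s^2(x,y)}{C(t-s)}\right).
\end{equation}

\section{Step 1: integral lower curvature bound}\label{sec:one}

In this section we prove Theorem \ref{thm:integral}. Where the curvature of the flow is very small, we linearize the comparison inequality of $X$. At most of the other points, we show that the flow almost splits off $\R^{n-2}$.

\subsection{Linearizing the comparison inequality}
Let $L\geq C$ be a parameter. Put
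\[
a=L^{-n-1},\qquad s=L^{-N_0},
\]
where $N_0(n)$ is so large that $L^ns^{1/20}\leq a^{10n}$. For $L\sqrt t\leq1$, define the scale-invariant quantity
\[
\theta=\theta(x,t)=t^{-n/2}\int_0^t(t/\sigma)^{1/20}\int_{B(x,L\sqrt t)}|\Rm|\,d\mu_\sigma\,d\sigma .
\]
It is finite by (c). We write $O_*(q)$ for a quantity bounded by $L^Cq$.

\begin{lemma}\label{lem:chart}
There is $N$ such that the following holds if $\theta\leq L^{-N}$. Rescale $X$ and the flow so that $t=1$. Then $g_s$-normal coordinates at $x$ exist on $\{|y|\leq100\sqrt L\}$, and on this set:
\begin{enumerate}
\item For $\sigma\in[s,1]$, the metric $g_\sigma$ is Euclidean up to $O_*(\theta)$ in $C^6$. At time $1$ we have $|\Rm|+|\nabla\Rm|\leq C\theta$.
\item Let $e(y,z)$ be the least number such that $|d-d_s|(y,z)\leq e$ and some $d$-midpoint $m$ of $y,z$ satisfies $d_s(y,m),d_s(z,m)\leq\frac12d_s(y,z)+e$. Then
\[
\iint_{|y|,|z|\leq3\sqrt L}e\,dy\,dz\leq Ca^{10n}\theta+O_*(\theta^2).
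\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (a), near time $\sigma$ the curvature solves a linear parabolic system whose coefficients are bounded at scale $\sqrt\sigma$. The mean value inequality and interior estimates give $|\nabla^j\Rm|\leq C_j\sigma^{-C_j}\theta$ on $B(x,L/2)\times[s,1]$. For large $N$ the curvature there is at most $L^{-2}$, so the injectivity radius of $g_s$ at $x$ is at least $cL$ by \cite{CGT}. This gives the coordinates and (1).

For $\sigma<s$, the map $\Phi=\Phi_\sigma:(X,g_s)\to(X,d)$ has pointwise bilipschitz constant at most $J=\exp(\zeta_\sigma+C\int_\sigma^s|\Rm|\,d\tau)$. By (a),
\[
F:=J^{n+1}-1\leq C\int_\sigma^s(s/\tau)^{C\varepsilon}|\Rm|\,d\tau+C(s/\sigma)^{C\varepsilon}\zeta_\sigma .
\]
Using \eqref{eq:compare} and (c), we get $\limsup_{\sigma\to0}\int_{B(x,L)}F\,d\mu_s\leq Cs^{1/20}\theta$.

Let $e_\sigma$ be defined like $e$, with $\Phi^*d$ in place of $d$. The coordinate segment $[y,z]$ has $g_s$-length $d_s(y,z)+O_*(\theta^2)$. So for almost every pair,
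\[
d(\Phi y,\Phi z)\leq d_s(y,z)+O_*(\theta^2)+C\int_{[y,z]}F .
\]
Conversely, if $\gamma$ is a geodesic from $\Phi y$ to $\Phi z$, then $\Phi^{-1}$ maps each half of $\gamma$ to a curve of $g_s$-length at most
\[
\tfrac12d(\Phi y,\Phi z)+\int_\gamma(J-1)\circ\Phi^{-1}.
\]
These two estimates bound $e_\sigma$. On the set of pairs with $J(y),J(z)\leq2$, the measure $dy\,dz$ is comparable to the pullback of $\mu\times\mu$. We integrate over this set, using the Euclidean segment inequality for the first error. For the second we use (A3) and the bound $J^n$ for the Jacobian of $\Phi$. The remaining pairs have measure at most $CL^{n/2}\int F$, and for them we use $e_\sigma\leq C\sqrt L$. Altogether $\iint e_\sigma\leq CL^n\int_{B(x,L)}F\,d\mu_s+O_*(\theta^2)$. Since $\Phi_\sigma$ converges uniformly to the identity, $e\leq\liminf e_\sigma$, and (2) follows from Fatou's lemma.
\end{proof}

Let $\psi$ be the Euclidean heat kernel at time $1-s$, cut off to $\{|y|\leq\sqrt L\}$ and normalized to have integral one. The cutoff causes relative errors of size $e^{-cL}$, which are smaller than any fixed power of $1/L$, up to a constant.

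\begin{lemma}\label{lem:linear}
At every point with $L\sqrt t\leq1$ we have $t(\kappa-k)_+\leq C(at+a\theta+L^N\theta^2)$.
\end{lemma}

\begin{proof}
The left side is at most $C$. After increasing $N$, we may therefore assume that Lemma \ref{lem:chart} applies. We rescale as in that lemma, so that $X$ has curvature at least $\kappa'=\kappa t$. Let $h$ be the difference between $g_s$ and the Euclidean metric, let $\bar h(z)=\int\psi(y)h(y+z)\,dy$, and let $S$ denote the linearized curvature tensor. The components of $\Rm$ solve the Euclidean heat equation on $[s,1]$ up to $O_*(\theta^2)$, and $\Rm(g_s)=S(h)+O_*(\theta^2)$. Hence
\begin{equation}\label{eq:Sh}
S(\bar h)(z)=\Rm(x,1)+O(a\theta)+O_*(\theta^2)\qquad\text{for }|z|\leq2a .
\end{equation}

Fix a plane $\Pi$, and an equilateral triangle in $\Pi$ with center $0$ and circumradius $a$. Choose points $\xi_1,\xi_2,\xi_3$ independently and uniformly in the balls of radius $a^2$ about its vertices, and choose $y$ with density $\psi$. Put $x_i=y+\xi_i$. Let $p$ be the barycenter of the $x_i$ and let $A$ be the Euclidean area of their triangle. For a distance function $\varrho$, set
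\[
E(\varrho)=3\sum_i\varrho(p,x_i)^2-\sum_{i<j}\varrho(x_i,x_j)^2 .
\]
This is the four-point expression of \cite{St} and \cite{LP}. It vanishes for the Euclidean distance.

Let $l_i=d(p,x_i)$. The three $\kappa'$-comparison angles $\alpha_{ij}$ at $p$ have sum at most $2\pi$. They can be increased to the angles between three vectors in a plane, so $\sum_{i,j}l_il_j\cos\alpha_{ij}\geq0$, where $\alpha_{ii}=0$. With Euclidean comparison angles this sum equals $E(d)$. By \eqref{eq:compare} the triangles $px_ix_j$ are uniformly nondegenerate. By Legendre's theorem, $\alpha_{ij}$ exceeds the Euclidean angle by $\kappa'/3$ times the area of the comparison triangle, up to $O(|\kappa'|a^4)$. To leading order this area is $A/3$. Writing $\bar e$ for the sum of $e$ over the six pairs, we obtain
\begin{equation}\label{eq:Elower}
E(d_s)\geq E(d)-C\bar e\geq\tfrac49\kappa'A^2-C\bar e-C|\kappa'|\big(a^6+O_*(\theta)\big).
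\end{equation}
Each of the six pairs has a probability density bounded by $Ca^{-2n}$. So the mean of $\bar e$ is at most $Ca^{8n}\theta+O_*(\theta^2)$.

On the other hand,
\[
d_s(y',z')^2=|y'-z'|^2+\int_0^1h_{y'+\tau(z'-y')}(z'-y',z'-y')\,d\tau+O_*(\theta^2).
\]
Thus the mean of $E(d_s)$ over $y$ equals $\mathcal L(\bar h)+O_*(\theta^2)$, where $\mathcal L$ is a linear functional supported on the triangle $\xi_1\xi_2\xi_3$. For arbitrary Euclidean points we have $E=|\sum(x_i-p)|^2$, which vanishes to second order at our configuration. Hence $\mathcal L$ annihilates Lie derivatives of the Euclidean metric. Modulo such a Lie derivative, and with the origin at the barycenter, $\bar h$ is given by the linearized formula for normal coordinates,
\[
\bar h_{ij}(z)=-2\int_0^1\tau(1-\tau)S(\bar h)_{ipjq}(\tau z)\,z^pz^q\,d\tau .
\]
If $S(\bar h)$ is constant, with sectional curvature $k_0$ on the plane of the triangle, then the radial segments contribute nothing to $\mathcal L$, and each side contributes $\frac13k_0(2A/3)^2$. That plane is within $Ca$ of $\Pi$. So by \eqref{eq:Sh},
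\[
\mathcal L(\bar h)=\tfrac49A^2\big(\sec_{g_1}(\Pi)+O(a\theta)+O_*(\theta^2)\big).
\]
We compare this with the mean of \eqref{eq:Elower} and divide by $a^4$. Since $|\kappa'|O_*(\theta)\leq a|\kappa'|+O_*(\theta^2)$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:scalar}
We have $R\geq-C$ and $\int|\Rm|\,d\mu_t\lesssim t^{-C\varepsilon}$. Consequently,
\begin{equation}\label{eq:theta}
K\leq CG,\qquad \mu_t\leq C\mu,\qquad \int\theta\,d\mu_t\lesssim L^nt^{1-C\varepsilon}.
\end{equation}
\end{lemma}

\begin{proof}
A curvature tensor with $\sec\geq0$ is bounded by a multiple of its scalar curvature, so $|\Rm|\leq C_0R+Ck_-$. Combining Lemma \ref{lem:linear} with $tk_-\leq C\varepsilon$, we find a constant $\Lambda(n)$ such that
\begin{equation}\label{eq:absorb}
|\Rm|\leq C_0(R+\Lambda)+C(a+L^N\sqrt\varepsilon)\,\theta/t .
\end{equation}

Let $v$ solve $-\partial_tv=\Delta v-Rv$, with smooth positive data at a time $t_1$. Then $Y(t)=\int(R+\Lambda)v\,d\mu_t$ is nondecreasing, since $Y'=2\int|\Ric|^2v\,d\mu_t$. We have
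\[
(-\partial_t-\Delta)|\nabla v|\leq C\varepsilon t^{-1}|\nabla v|+C\varepsilon t^{-3/2}v ,
\]
so the maximum principle gives $|\nabla v|\leq(C_vt^{-C\varepsilon}+C\varepsilon t^{-1/2})v$. Suppose that $\varepsilon\leq c/L$ and that $t\leq T$, where $T$ is small depending on $v$ and $X$. Then $v(\cdot,t)$ varies by at most a factor of $2$ on balls of radius $L\sqrt t$. For $\sigma<t$, using \eqref{eq:gauss} and $\int G\,d\mu_t=1$, we also get
\[
v(y,\sigma)=\int K(x,t;y,\sigma)v(x,t)\,d\mu_t(x)\geq c(\sigma/t)^{C\varepsilon}v(y,t).
\]
Put $V(t)=\int|\Rm|v\,d\mu_t$. Integrating \eqref{eq:absorb} against $v$ now gives
\[
V(t)\leq C_0Y(t)+\frac{C(L^{-1}+L^N\sqrt\varepsilon)}{t}\int_0^t(t/\sigma)^{1/15}V(\sigma)\,d\sigma .
\]
The integral $\int_0^Tt^{-1/10}V\,dt$ is finite, by (c) and the bound $v\leq C_vt^{-C\varepsilon}$. We multiply the last inequality by $t^{-1/10}$ and integrate. By Fubini's theorem the last term can be absorbed, if we first take $L=L(n)$ large and then $\varepsilon$ small. Thus
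\[
0\leq\int_0^Tt^{-1/10}V\,dt\leq CT^{9/10}Y(t_1).
\]
Since the data of $v$ were arbitrary, $R\geq-\Lambda$.

Next take $v(\cdot,1)=1$, so that $v\geq t^{C\varepsilon}$. We get $\int_{T/2}^T\int|\Rm|\,d\mu_t\,dt\lesssim T^{1-C\varepsilon}$ for all small $T$. The second claim follows, because $\frac{d}{dt}\int|\Rm|\,d\mu_t\leq C\varepsilon t^{-1}\int|\Rm|\,d\mu_t$. Finally, $R\geq-\Lambda$ gives $K\leq CG$, and also $\mu_t\leq C\mu_\sigma$ for $\sigma<t$. Letting $\sigma\to0$ and using (b), we get $\mu_t\leq C\mu$. The bound for $\int\theta$ follows from Fubini's theorem.
\end{proof}

\subsection{Semiconcave functions}
Let $u$ be $1$-Lipschitz on $X$, and let $w$ solve the heat equation with $w(\cdot,t_0)=u$. By \eqref{eq:gauss}, \eqref{eq:theta} and interior estimates, for small $t$ we have
\begin{equation}\label{eq:w}
|w-u|\leq C\sqrt t\quad(t\geq t_0),\qquad|\nabla^jw|\leq C_jt^{(1-j)/2}\quad(t\geq2t_0,\ j\geq1).
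\end{equation}

\begin{lemma}\label{lem:concave}
There are $\beta(n),\beta'(n)>0$ with the following property. If $t$ is small, $u$ is $1$-Lipschitz and $\lambda$-concave with $\lambda\geq1$, and $t_0=t^{1+\beta'}$, then
\[
\int\big(\lambda_{\max}(\nabla^2w)-3\lambda\big)_+\,d\mu_t\lesssim\lambda t^\beta .
\]
\end{lemma}

\begin{proof}
Let $r=\sqrt t$, $L=r^{-\alpha}$ and $t_0=st$, where $\alpha(n)\leq1/N_0$ is chosen below. Fix $x$, and rescale the flow, $X$ and $u$ so that $t=1$. Then $u$ is $1$-Lipschitz and $\lambda r$-concave. Let $\mathcal H(x)$ be the supremum of $|\nabla^2w|+|\nabla^3w|$ over $B(x,1)$ at time $1$. We claim that
\begin{equation}\label{eq:pointH}
\lambda_{\max}(\nabla^2w)(x,1)\leq3\lambda r+Ca\mathcal H+Cr^{-C\varepsilon}\big(a\sqrt\theta+L^N\theta\big)+CL^Nr^2 .
\end{equation}
By \eqref{eq:w} we may assume that Lemma \ref{lem:chart} applies. We may also assume that $u(x)=0$.

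By \eqref{eq:compare}, $d\leq2(s/\sigma)^{C\varepsilon}d_s+2\sqrt\sigma$ for every $\sigma\leq s$. Hence $u$ is $\frac12$-H\"older in the coordinates, and, taking $\sigma=r^4$,
\begin{equation}\label{eq:lip}
d\leq Cr^{-C\varepsilon}d_s+2r^2 .
\end{equation}
The Euclidean heat evolution of a cutoff of $u$ therefore has first and second derivatives of size $O_*((\sigma-s)^{-3/4})$ at time $\sigma$, which is integrable in $\sigma$. Comparing it with $w$ by the maximum principle gives
\[
w(z,1)=\int\psi(y)u(y+z)\,dy+O_*(\theta)+O(r^2)\qquad\text{for }|z|\leq1 .
\]
Let $|\xi|\in[a/2,2a]$, and let $m$ be the midpoint of $y\pm\xi$ from Lemma \ref{lem:chart}(2). It lies within $C\sqrt e$ of the $g_s$-midpoint, which lies within $O_*(\theta)$ of $y$. Concavity and \eqref{eq:lip} give
\[
u(y+\xi)+u(y-\xi)-2u(y)\leq2\lambda r|\xi|^2+Cr^{-C\varepsilon}\big(\sqrt e+O_*(\theta)\big)+4r^2 .
\]
Fix a unit vector $\nu$. Average this over $y$ with density $\psi$, and over $\xi$ in the ball of radius $a^2$ about $a\nu$. The mean of $\sqrt e$ is at most $Ca^{4n}\sqrt\theta+O_*(\theta)$. By Taylor's formula, the mean of the left side is
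\[
a^2\big(\nabla^2w(\nu,\nu)+O(a\mathcal H)\big)+O_*(\theta)+O(r^2).
\]
This proves \eqref{eq:pointH}.

We now return to the original scale. Put $Y=r\int(\lambda_{\max}-3\lambda)_+\,d\mu_t$ and $Z=r\int|\nabla^2w|\,d\mu_t$. Since $\int\Delta w\,d\mu_t=0$, we have $Z\lesssim Y+\lambda r$. All derivatives of $w$ are bounded at scale $r$, by \eqref{eq:w}. So interpolation on balls of radius $Cr$ and Jensen's inequality give
\[
\int\mathcal H\,d\mu_t\lesssim Z^{1-\alpha/2}\leq r^{-\alpha/2}(Z+r).
\]
Choose $\alpha\leq1/(4N+4n)$. Integrating \eqref{eq:pointH} and using \eqref{eq:theta}, we obtain
\[
Y\lesssim r^{\alpha/2}(Y+\lambda r)+r^{1+\alpha-C\varepsilon}+r^{3/2}.
\]
Hence $Y\lesssim\lambda r^{1+\alpha/2}$ for small $r$.
\end{proof}

\subsection{Almost splitting}

\begin{lemma}\label{lem:split}
There is $\gamma_1(n)>0$ such that the following holds for small $t=r^2$. At each point outside a set of measure $\lesssim r^{5/2}$, there is an $(n-2)$-dimensional subspace whose unit vectors $v$ satisfy $|\Rm(v,\cdot,\cdot,\cdot)|\lesssim r^{\gamma_1-2}$.
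\end{lemma}

\begin{proof}
Put $\alpha=1/(6n+12)$, $\rho=r^{1-\alpha}$ and $\rho'=r^{1-\alpha/(4n)}$, so that $r\ll\rho'\ll\rho$.

We first find many almost straight segments in $X$. Cover $X$ by finitely many smooth $(1+\varepsilon)$-bilipschitz charts. In one chart, write each $u\in\cF$ as a difference of Lipschitz convex functions. Let $\varphi$ be the sum of all these convex functions, and let $\varphi_\rho$ be its mollification at scale $4\rho$. The map $z\mapsto z+\nabla\varphi_\rho$ is injective and bounded, so $\int\det(\Id+\nabla^2\varphi_\rho)\lesssim1$. Hence the third largest eigenvalue of $\nabla^2\varphi_\rho$ is at most $r^{(n+1)\alpha}/\rho=r^{-5/6}$ outside a set of measure $\lesssim r^{5/2}$.

Let $x$ lie outside this set, and let $e_1,\dots,e_{n-2}$ be orthonormal eigenvectors for the smallest eigenvalues. The measure $\partial_{e_i}^2\varphi$ has mass $\lesssim r^{(n+1)\alpha}\rho^{n-1}$ within distance $2\rho$ of $x$. So the nonnegative Lipschitz function $\varphi(z+\rho e_i)+\varphi(z-\rho e_i)-2\varphi(z)$ has integral $\lesssim r^{n+1}$ over $\{|z-x|\leq\rho\}$. Its value at $x$ is therefore $\lesssim r$. With $q_i^\pm=x\pm\rho e_i$, this gives
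\[
|u(q_i^+)+u(q_i^-)-2u(x)|\lesssim r\qquad\text{for all }u\in\cF .
\]
If $m$ is a midpoint of $q_i^\pm$, then $u(x)-u(m)\lesssim r+\rho^2\lesssim r$ by semiconcavity. By (A2), $d(x,m)\lesssim r$.

It follows that the angle subtended by $q_i^+$ and $q_i^-$ at any point of $B(x,100\rho')$ is at least $\pi-\eta$, where $\eta$ is an $X$-dependent multiple of $(\rho'/\rho)^{1/2}$. Let $u_i^\pm$ be the $(C/\rho)$-concave modifications of $d(q_i^\pm,\cdot)$. Triangles in a space of directions have perimeter at most $2\pi$. So by the first variation formula, $u_i^++u_i^-$ is $\eta$-Lipschitz on $B(x,50\rho')$.

Next we transfer this to the flow. Choose $\tau=r^N\leq t/2$ with $\tau^\beta\leq r^n$. Let $w_i^\pm$ be the heat evolutions of $u_i^\pm$ from time $\tau^{1+\beta'}$. By \eqref{eq:gauss} and interior estimates, $|\nabla(w_i^++w_i^-)|\lesssim\eta$ on $B(x,10\rho')$ at time $\tau$. Every symmetric tensor satisfies $|H|\leq2n\lambda_{\max}(H)_+-\tr H$. We apply this to $\nabla^2w_i^\pm$, add the two inequalities, and integrate by parts against a cutoff function at scale $\rho'$. By Lemma \ref{lem:concave},
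\[
\int_{B(x,\rho')}|\nabla^2w_i^+|\,d\mu_\tau\lesssim(\rho')^n/\rho+\eta(\rho')^{n-1}\lesssim r^{n-1+\alpha/4}.
\]
By \eqref{eq:hess}, $(\partial_t-\Delta)|\nabla^2w|\leq C\varepsilon t^{-1}|\nabla^2w|$. We propagate the last bound from time $\tau$ to time $t$ using \eqref{eq:gauss}. This costs a factor $(t/\tau)^{C\varepsilon}\leq r^{-\alpha/20}$, and the contribution from outside $B(x,\rho')$ is smaller than any power of $r$. Thus
\begin{equation}\label{eq:smallH}
r|\nabla^2w_i^+|\lesssim r^{\alpha/5}\qquad\text{on }B(x,\rho'/2)\text{ at time }t .
\end{equation}
Interpolation with \eqref{eq:w} gives $r^2|\nabla^3w_i^+|(x)\lesssim r^{\alpha/10}$. By the Ricci identity, the same bound holds for $r^2|\Rm(\nabla w_i^+,\cdot,\cdot,\cdot)|$.

It remains to see that these $n-2$ gradients are uniformly independent. For $i\neq j$, the comparison angles at $x$ between $q_i^\pm$ and $q_j^+$ are $\pi/2+O(\varepsilon)+o(1)$. So both $u_i^\pm$ have initial derivative at least $-C\varepsilon-o(1)$ along a geodesic from $x$ to $q_j^+$. Let $y_j$ be the point of this geodesic at distance $Dr$ from $x$. Since the $u_i^\pm$ are $(C/\rho)$-concave and their sum is $\eta$-Lipschitz,
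\[
u_i^+(y_j)-u_i^+(x)=Dr\big(-\delta_{ij}+O(\varepsilon)+o(1)\big).
\]
Write $y_j=\exp_x(Dr\xi_j)$ with respect to $g_t$, where $|\xi_j|\leq3$. By \eqref{eq:w} and \eqref{eq:smallH}, $dw_i^+(\xi_j)=-\delta_{ij}+O(\varepsilon+1/D)+o(1)$. Taking $D=D(n)$ large proves the lemma, with $\gamma_1=\alpha/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Let $t=r^2$, and let $\Omega$ be the exceptional set in Lemma \ref{lem:split}. Outside $\Omega$, the curvature tensor agrees up to $\lesssim r^{\gamma_1-2}$ with that of the product of a surface and $\R^{n-2}$. Since $R\geq-C$, outside $\Omega$ we have
\[
(\kappa-k)_+\lesssim r^{\gamma_1-2},\qquad\big|2|\Ric|^2-R^2\big|\lesssim r^{\gamma_1-2}|\Rm| .
\]

Let $N$ be as in Lemma \ref{lem:linear}, and choose $L$ so that $L^{N+2n+1}=r^{-\gamma_1/2}$. By \eqref{eq:theta}, the set $\{\theta>aL^{-N}\}$ has measure $\lesssim r^{2-\gamma_1/2-C\varepsilon}$. On its complement, Lemma \ref{lem:linear} gives $(\kappa-k)_+\leq Ca(1+\theta/t)$. On $\Omega$ we use (a). Adding the three contributions,
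\[
\int(\kappa-k)_+\,d\mu_t\lesssim r^{\gamma_1/2-C\varepsilon}+L^{-1}r^{-C\varepsilon}+r^{1/2}\lesssim t^\gamma
\]
for some $\gamma(n)>0$, once $\varepsilon$ is small. Moreover,
\[
\left|\frac{d}{dt}\int R\,d\mu_t\right|=\left|\int\big(2|\Ric|^2-R^2\big)\,d\mu_t\right|\lesssim r^{\gamma_1-2-C\varepsilon}+r^{-3/2},
\]
which is integrable in $t$. So $\int R\,d\mu_t$ is bounded. Since $|\Rm|\leq C_0R+Ck_-$, so is $\int|\Rm|\,d\mu_t$.
\end{proof}

\section{Step 2: pointwise lower bound in dimension four}\label{sec:two}

From now on $n=4$. Let $\cR$ be the curvature operator, normalized to be $\Id$ on the unit sphere. It satisfies $\nabla_t\cR=\Delta\cR+Q(\cR)$, where $Q(\cR)=2(\cR^2+\cR^\#)$. The map $Q$ is defined on all symmetric operators on $\Lambda^2$. Let $Q(\cdot,\cdot)$ be its polarization, and put $\cD(\cP)=2Q(\cP,\Id)$. For curvature operators, $\cD(\cR)=4\Ric\wedge\operatorname{id}$ by \cite[Lemma 2.1]{BW}. In particular, for orthonormal vectors $v,v'$,
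\[
\langle\cD(\cR)(v\wedge v'),v\wedge v'\rangle=2\Ric(v,v)+2\Ric(v',v').
\]

We need two algebraic facts. First, the $\#$-product of nonnegative operators is nonnegative \cite{Ha}. Suppose that $\cP\geq0$, that $\omega$ is a unit vector with $\cP\omega=0$, and that $\mathcal S\leq b\Id$. Expanding $Q(\cP-\mathcal S)$, we find
\begin{equation}\label{eq:null}
\langle\cD(\cP)\omega,\omega\rangle\geq0,\qquad
\langle Q(\cP-\mathcal S)\omega,\omega\rangle\geq-b\langle\cD(\cP)\omega,\omega\rangle+\langle Q(\mathcal S)\omega,\omega\rangle .
\end{equation}
Second, for every real number $f$,
\begin{equation}\label{eq:star}
Q(\cR+f*)=Q(\cR)+Rf*{}+6f^2\Id .
\end{equation}
To see this, write $\cR$ on $\Lambda^+\oplus\Lambda^-$ with diagonal blocks $A_\pm$ and off-diagonal block $B$. By \cite{Ha}, the blocks of $\frac12Q$ are
\[
A_+^2+2A_+^\#+BB^T,\qquad A_-^2+2A_-^\#+B^TB,\qquad A_+B+BA_-+2B^\#,
\]
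where $A_\pm^\#$ is the cofactor matrix. Adding $f*$ replaces $A_\pm$ by $A_\pm\pm f$. This leaves the third block unchanged and adds $\pm2f\tr A_\pm+3f^2$ to the first two. Since $\tr A_\pm=R/4$, we get \eqref{eq:star}. If $X$ is not orientable, we regard $f$ below as an odd function on the orientation cover.

By the Finsler--Thorpe trick (\cite{Th}, \cite[Proposition 2.2]{BK}), at each point and time there is a number $f_t$ such that
\[
\cP=\cR-k\Id+f_t*\geq0 .
\]
If $\omega$ represents a plane of least curvature, then $\cP\omega=0$. This determines $f_t$ uniquely. So $f_t$ is continuous, and $|f_t|\leq C|\Rm|$.

\begin{lemma}\label{lem:L2}
For small $t$ we have $\int(\kappa-k)_+\,d\mu_t\lesssim t$ and $\int f_t^2\,d\mu_t\lesssim1$.
\end{lemma}

\begin{proof}
Let $m(t)$ be the first integral. The operator $*\cP$ has the same eigenvalues as $\cP^{1/2}{*}\cP^{1/2}$, so they are real, and one of them is zero. Hence $*(\cR-k\Id)=*\cP-f_t\Id$ has real eigenvalues, one of which is $-f_t$. Therefore
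\[
f_t^2\leq\tr\big(*(\cR-k\Id)\big)^2=\tr(*\cR)^2-kR+6k^2\leq\tr(*\cR)^2+Ck_-|\Rm|,
\]
where we used $R\geq12k$. The Gauss--Bonnet formula reads $\int\tr(*\cR)^2\,d\mu_t=8\pi^2\chi(X)$. Since $k_-\leq1+(\kappa-k)_+$, Theorem \ref{thm:integral} gives
\begin{equation}\label{eq:GB}
\int\big(f_t^2+k_-|\Rm|\big)\,d\mu_t\leq C_X+C\varepsilon\,m(t)/t .
\end{equation}

Since $\langle*\omega,\omega\rangle=0$, \eqref{eq:star} and \eqref{eq:null} give
\[
\langle Q(\cR)\omega,\omega\rangle=\langle Q(\cP+k\Id)\omega,\omega\rangle-6f_t^2\geq-Ck_-|\Rm|-6f_t^2 .
\]
Thus $(\partial_t-\Delta)(\kappa-k)_+\leq Ck_-|\Rm|+6f_t^2$. Integrating and using \eqref{eq:GB}, we get $m'\leq C_X+C\varepsilon m/t$. By Theorem \ref{thm:integral}, $t^{-C\varepsilon}m(t)\to0$ as $t\to0$, provided that $C\varepsilon<\gamma$. So $m\lesssim t$, and \eqref{eq:GB} gives the second claim.
\end{proof}

Since $\mu_s\leq C\mu$, there is a sequence $s\to0$ along which the measures $|f_s|\mu_s$ converge weakly to $F\mu$, for some $F\in L^2(\mu)$. For $A\geq1$, define
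\[
\Gamma_t(x)=\int_{\{F>A\}}\Big(1+\frac{d(x,y)}{\sqrt t}\Big)^{-5}F^2(y)\,d\mu(y),\qquad \vartheta_A=\int_{\{F>A\}}F^2\,d\mu .
\]
Then $\Gamma_t\leq\vartheta_A$, and $\vartheta_A\to0$ as $A\to\infty$. All implicit constants below are independent of $A$. The Gaussian bound \eqref{eq:gauss} and the volume bounds give the usual convolution estimates
\begin{equation}\label{eq:conv}
G_{t,\sigma}[1]\lesssim1,\qquad G_{t,\sigma}[\sigma^{-2}\Gamma_\sigma]\lesssim t^{-2}\Gamma_t .
\end{equation}

For a $1$-Lipschitz function $u$, the heat evolutions of $u$ from time $t_0$ converge as $t_0\to0$, by \eqref{eq:w} and the maximum principle. We call the limit $w_u$. It also satisfies \eqref{eq:w}.

\begin{proposition}\label{prop:point}
For small $t\leq A^{-2}$, the following hold.
\begin{enumerate}
\item Every plane $\Pi$ satisfies $\sec(\Pi)\geq\kappa-4t\tr_\Pi\Ric-C_X(A^2t+\Gamma_t/t)$.
\item If $u$ is $1$-Lipschitz and $\lambda$-concave with $\lambda\geq1$, then $\nabla^2w_u\leq C_X(\lambda+\Gamma_t/\sqrt t)\,g_t$.
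\end{enumerate}
\end{proposition}

\begin{proof}
Fix $s$ in the sequence above. Let $f$ solve $\partial_tf=\Delta f+Rf$ with $f(\cdot,s)=f_s$. Put
\[
\mathcal T=\cR+f*{}-\kappa\Id+2t\cD(\cR),
\]
and let $\ell$ be the negative part of the least eigenvalue of $\mathcal T$. By \eqref{eq:star},
\begin{equation}\label{eq:T}
(\nabla_t-\Delta)\mathcal T=Q(\cR+f*)-6f^2\Id+2\cD(\cR)+2t\cD(Q(\cR)).
\end{equation}
At a point where $\ell>0$, let $\omega$ be a unit null vector of $\cP=\mathcal T+\ell\Id\geq0$. Then $\cR+f*=\cP-\mathcal S$, where $\mathcal S=(\ell-\kappa)\Id+2t\cD(\cR)$ has operator norm at most $\ell+2$. In particular $k_-\leq\ell+2$. By \eqref{eq:null},
\begin{align*}
\langle Q(\cR+f*)\omega,\omega\rangle&\geq-(\ell+2)\langle\cD(\cP)\omega,\omega\rangle-C(\ell+2)^2\\
&\geq-2\langle\cD(\cR)\omega,\omega\rangle-C\ell|\Rm|-C(1+\ell^2+f^2).
\end{align*}
The first term cancels the term $2\cD(\cR)$ in \eqref{eq:T}. The Ricci tensor of $Q(\cR)$ is $2\Rm(\Ric)\geq-Ck_-|\Rm|$, so the last term in \eqref{eq:T} is at least $-C(1+\ell)$. Also $\ell\leq C|\Rm|+|f|+2$, so $\ell^2\leq C\ell|\Rm|+C(1+f^2)$. We conclude that
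\[
(\partial_t-\Delta-R)\ell\leq C\varepsilon t^{-1}\ell+C(1+f^2),
\]
and hence
\begin{equation}\label{eq:duhamel}
\ell(t)\leq(t/s)^{C\varepsilon}G_{t,s}[\ell(s)]+C\int_s^t(t/\sigma)^{C\varepsilon}G_{t,\sigma}[1+f^2(\sigma)]\,d\sigma .
\end{equation}

Now let $s\to0$. Since $\cD(\cR)\geq-12k_-$, we have $\ell(s)\leq(\kappa-k)_++24sk_-$. So $\int\ell(s)\,d\mu_s\lesssim s$, and the first term in \eqref{eq:duhamel} tends to zero. For fixed $y$ and $\sigma$, \eqref{eq:gauss} gives
\[
\limsup_{s\to0}|f(y,\sigma)|\lesssim\sigma^{-2}\int\Big(1+\frac{d(y,z)}{\sqrt\sigma}\Big)^{-5}F(z)\,d\mu(z).
\]
By Cauchy--Schwarz, $\limsup f^2(y,\sigma)\lesssim A^2+\sigma^{-2}\Gamma_\sigma(y)$. By Lemma \ref{lem:L2} and Schur's test, $\|f(\sigma)\|_{L^2}\lesssim1$ uniformly in $s$ and $\sigma$. Also $|f(\sigma)|\lesssim1/\sigma$ for $\sigma\geq2s$. These bounds allow us to take the upper limit inside the integrals in \eqref{eq:duhamel}. With \eqref{eq:conv}, we get $\limsup\ell(t)\lesssim A^2t+\Gamma_t/t$. Evaluating $\mathcal T$ on the plane $\Pi$ proves (1).

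For (2), let $w$ be the heat evolution of $u$ from time $\tau^{1+\beta'}$. Let $h=h_1\geq\dots\geq h_4$ be the eigenvalues of $H=\nabla^2w$. In an eigenbasis, $2\Ric_{11}\leq R+6k_-$. So where $h>0$,
\[
2\Rm(H)_{11}=2h\Ric_{11}-2\sum_jR_{1j1j}(h-h_j)\leq Rh+Ck_-|H| .
\]
By \eqref{eq:hess}, \eqref{eq:w} and (1), it follows that $(\partial_t-\Delta-R)h_+\lesssim t^{-1/2}(1+\Gamma_t/t)$. By Lemma \ref{lem:concave}, at time $\tau$ we have $h_+\leq3\lambda$ up to an error whose integral tends to zero with $\tau$. We apply Duhamel's formula and \eqref{eq:conv}, and let $\tau\to0$. This gives (2).
\end{proof}

The term $t\Ric$ in (1) is bounded, but it need not tend to zero. The next lemma will allow us to remove it. Put $U=-\sum_{u\in\cF}w_u$.

\begin{lemma}\label{lem:ric}
For every $\eta>0$ there is $c_\eta>0$ such that the following holds for all sufficiently small $t$. If $v$ is a unit vector with $t\Ric(v,v)\geq\eta$, then $\sqrt t\,\nabla^2U(v,v)\geq c_\eta$.
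\end{lemma}

\begin{proof}
Suppose not. Rescale parabolically along a sequence of counterexamples with $t\to0$, subtract constants from the $w_u$, and pass to a pointed limit. Apply Proposition \ref{prop:point} with $A$ arbitrarily large. It shows that the limit is a complete Ricci flow with $\sec\geq0$, on which the $w_u$, $u\in\cF$, are concave solutions of the heat equation. At time $1$ there is a vector $v$ with $\Ric(v,v)\geq\eta$ and $\nabla^2U(v,v)=0$.

By \eqref{eq:hess} and Hamilton's strong maximum principle \cite[Lemma 8.2]{Ha}, the kernel $\mathcal K$ of $\nabla^2U$ at time $1$ is a parallel distribution. Each $\nabla^2w_u$ vanishes on $\mathcal K$, so the projections of the gradients $\nabla w_u$ to $\mathcal K$ are parallel vector fields. If they did not span $\mathcal K$, all the $w_u$ would be constant along some complete geodesic. By (A2), \eqref{eq:w} and \eqref{eq:compare}, a set on which all the $w_u$ are constant has diameter at most $C$. For small $\varepsilon$ this contradicts the lower bound $c/\sqrt\varepsilon$ for the injectivity radius. So $\mathcal K$ is spanned by parallel vector fields, and $\Ric(v,v)=0$. This is a contradiction.
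\end{proof}

\section{Step 3: removing the error}\label{sec:three}

The following deformation lemma holds in every dimension.

\begin{lemma}\label{lem:repair}
For each $\Lambda\geq1$ there are $\bar b,C'>0$, depending only on $\Lambda$ and $n$, with the following property.

Let $(M^n,g)$ be a closed Riemannian manifold, let $r>0$, and let $|\kappa'|\leq\Lambda$. For $j$ in a finite set, let $\Omega_j\subset M$, $B_j\in C^\infty(M)$ and $b_j\geq0$, with $0<b=\sum b_j\leq\bar b$. Put $\varphi=\sum b_j1_{\Omega_j}$. Suppose that:
\begin{enumerate}
\item $|B_j|+|\nabla B_j|\leq\Lambda$ and $H_j:=\nabla^2B_j+\Lambda(1+\varphi/r)g\geq0$ on $M$;
\item $\nabla^2B_j\geq(\Lambda r)^{-1}g$ on $\Omega_j$;
\item $\sec(\Pi)\geq\kappa'-\Lambda\varphi/r^2-\sum b_j\tr_\Pi H_j$ for every plane $\Pi$.
\end{enumerate}
Then there is a smooth metric $g'$ with $|g'-g|_g\leq C'b$ and $\sec(g')\geq\kappa'-C'b$.
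\end{lemma}

\begin{proof}
We first make the functions uniformly semiconvex. Let $\bar B=\sum b_jB_j$. If $b\leq1/(2\Lambda^2)$, then by (1) and (2),
\[
\nabla^2\bar B\geq\frac{\varphi}{\Lambda r}-b\Lambda\Big(1+\frac\varphi r\Big)\geq\frac{\varphi}{2\Lambda r}-b\Lambda .
\]
So the functions $F_j=B_j+2\Lambda^2\bar B$ satisfy $P_j:=\nabla^2F_j+2\Lambda g\geq H_j\geq0$. We add one more index $0$, with
\[
b_0=b,\qquad F_0=b^{-1}\sum_{j\neq0}b_jF_j,\qquad P_0=b^{-1}\sum_{j\neq0}b_jP_j .
\]
From now on sums include this index. Define
\[
\tilde g=g+\Lambda^3\sum b_j\,dF_j\otimes dF_j .
\]
This is the metric induced on a graph in the product of $M$ with a Euclidean space. Let $v,v'$ be a $g$-orthonormal basis of $\Pi$, and let $\det$ and $\tr$ refer to restrictions to $\Pi$. The Gauss equation gives
\[
\widetilde{\Rm}(v,v',v,v')=\sec_g(\Pi)+\Lambda^3\sum b_j\det\nabla^2F_j-\sum_{i=1}^n\det T_i ,
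\]
where $T_i=\Lambda^3\sum b_j\,dF_j(e_i)\nabla^2F_j$ and $(e_i)$ is a $\tilde g$-orthonormal basis.

We have $\pm T_i\leq C'b(P_0+g)$, so $|\det T_i|\leq C'b^2(\det P_0+\tr P_0+1)$. Also $\det\nabla^2F_j\geq\det P_j-2\Lambda\tr P_j$. By (2),
\[
\Lambda^3\sum b_j\det P_j\geq\Lambda\varphi/r^2+\Lambda^3b\det P_0 .
\]
The first term on the right cancels the term $\Lambda\varphi/r^2$ in (3). For small $b$, the second absorbs $C'b^2\det P_0$. Hence
\begin{equation}\label{eq:graph}
\sec_{\tilde g}(\Pi)\geq\kappa'-C'b(1+\tr P_0).
\end{equation}

The remaining error is linear in $P_0$, and a conformal change removes it. The Hessian of $F_0$ with respect to $\tilde g$ satisfies
\[
\tilde\nabla^2F_0=\nabla^2F_0-\sum_idF_0(e_i)T_i\geq\tfrac12P_0-C'g .
\]
Let $g'=e^{-2\phi}\tilde g$ with $\phi=DbF_0$. Then
\[
e^{-2\phi}\sec_{g'}(\Pi)\geq\sec_{\tilde g}(\Pi)+\tr^{\tilde g}_\Pi\tilde\nabla^2\phi-|d\phi|^2_{\tilde g}.
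\]
For $D=D(n,\Lambda)$ large, the middle term absorbs the term $C'b\tr P_0$ in \eqref{eq:graph}, at the cost of increasing $C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a small $\eta>0$. Choose $A$ with $\vartheta_A\leq\eta$, and let $t=r^2\leq\eta A^{-2}$ be sufficiently small. We check the hypotheses of Lemma \ref{lem:repair} for $g=g_t$, with $\Lambda$ depending only on $X$.

Let $\{x_j\}$ be a maximal $r$-separated subset of $X$. Put $\Omega_j=B(x_j,r)$ and $b_j=\sup_{\Omega_j}\Gamma_t$. Then $\Gamma_t\leq\varphi$ and $\sum b_j\lesssim\vartheta_A\leq\eta$.

The functions $u_j=\min_{u\in\cF}(u-u(x_j))$ are $1$-Lipschitz and uniformly semiconcave. By Proposition \ref{prop:point}(2), $W_j=-w_{u_j}(\cdot,t)$ satisfies $\nabla^2W_j\geq-C_X(1+\varphi/r)$. Let $\varrho=d_t(x_j,\cdot)$. By (A2), \eqref{eq:compare} and \eqref{eq:w}, there is a universal constant $C_1$ such that
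\[
\varrho/C_1-C_1r\leq W_j\leq C_1(\varrho+r)\qquad\text{where }\varrho\leq1/4 .
\]
We round off the tip of this cone. Put $D=4C_1(8C_1+4)$ and
\[
q=(7C_1+2)r+\frac{\varrho^2}{2C_1Dr}.
\]
For small $\varepsilon$, the function $q$ is smooth on $\{\varrho\leq Dr\}$, and there $\nabla^2q\geq(2C_1Dr)^{-1}g_t$. Moreover, $q\geq W_j+2r$ on $\Omega_j\subset\{\varrho\leq6r\}$, and $q\leq W_j-2r$ on $\{Dr/2\leq\varrho\leq Dr\}$. Let $\chi$ be a smooth convex function with $\chi(z)=|z|$ for $|z|\geq r$. Define
\[
B_j=\tfrac12\big(W_j+q+\chi(W_j-q)\big)\ \text{ on }\{\varrho\leq Dr\},\qquad B_j=W_j\ \text{ elsewhere}.
\]
The gradient of $B_j$ is a convex combination of those of $W_j$ and $q$, and its Hessian is at least the same combination of their Hessians. So $B_j$ satisfies (1) and (2).

We add one further function $B_*=U$, with $\Omega_*=\emptyset$ and weight $b_*=\eta$. It also satisfies (1), by Proposition \ref{prop:point}(2). By (a) and Lemma \ref{lem:ric}, for sufficiently small $t$ every unit vector $v$ satisfies
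\[
4t\Ric(v,v)\leq4\eta+\eta H_*(v,v).
\]
Proposition \ref{prop:point}(1) now gives (3), with $\kappa'=\kappa-C_X\eta$. The total weight is $\lesssim\eta$. So Lemma \ref{lem:repair} yields a smooth metric $g'$ with
\[
|g'-g_t|_{g_t}\lesssim\eta,\qquad\sec(g')\geq\kappa-C_X\eta .
\]

Let $\eta\to0$ and $t\to0$, and push these metrics forward by $\Phi_t$. We obtain smooth metrics $g_i$ on $X$ with $\sec(g_i)\geq\kappa-o(1)$. By (b) and (c), they are uniformly bilipschitz to $g_0$ and converge to $g_0$ in $L^1$. Both $X$ and the manifolds $(X,g_i)$ satisfy the segment inequality, with uniform constants. Measuring the geodesics of each metric in the other one, we get
\[
\iint|d_{g_i}-d|\,d\mu\,d\mu\lesssim\|g_i-g_0\|_{L^1}\longrightarrow0 .
\]
The functions $d_{g_i}$ are uniformly Lipschitz, so they converge to $d$ uniformly. Undoing the initial scaling and passing to a subsequence completes the proof.
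\end{proof}

\appendix
\section{Ricci--DeTurck flow from a metric of bounded variation}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Let $g_0$, $\bar g$ and $\varepsilon'$ be as in (A1). In this appendix, norms and derivatives refer to $\bar g$. After scaling, $\bar g$ has injectivity radius at least $100$, and its curvature and the first ten derivatives of its curvature are small.

Let $\gamma_t$ be the evolution of $g_0$ under the linear heat equation for the rough Laplacian of $\bar g$. Then $|\nabla^j(\gamma_t-\bar g)|\leq C\varepsilon't^{-j/2}$ for $j\leq4$. Since $g_0$ has bounded variation,
\[
\|\gamma_t-g_0\|_{L^1}+\sqrt t\,\|\nabla\gamma_t\|_{L^1}+t\|\nabla^2\gamma_t\|_{L^1}\lesssim\sqrt t .
\]
The Ricci--DeTurck equation with background metric $\bar g$ has the form
\[
\partial_tg=g^{pq}\nabla_p\nabla_qg+g^{-1}*g^{-1}*\nabla g*\nabla g+g^{-1}*g*\Rm(\bar g),
\]
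where $*$ now denotes contraction. So $\gamma_t$ solves it up to an error $E_t$ with $|E_t|\lesssim t^{-1}$ and $\|E_t\|_{L^1}\lesssim t^{-1/2}$. In particular $\|E_t\|_{L^2}^2\lesssim t^{-3/2}$.

Start the Ricci--DeTurck flow $\hat g_t$ from $\gamma_\tau$ at time $\tau>0$. By Simon \cite{Si}, it exists for a time $T(n,\varepsilon')>0$, stays $C\varepsilon'$-close to $\bar g$, and satisfies $|\nabla^j\hat g_t|\leq C_j(t-\tau)^{-j/2}$. For $j\leq4$ the constants depend only on $n$. The difference $h=\hat g_t-\gamma_t$ satisfies
\[
|\partial_th-\hat g^{pq}\nabla_p\nabla_qh|\leq C\big(|\nabla h|^2+\varepsilon't^{-1/2}|\nabla h|+(\varepsilon't^{-1}+1)|h|\big)+|E_t| .
\]
We pair this with $h$ and integrate by parts, as in the $L^2$ estimate of \cite{DSS}. Since $|h|\leq C\varepsilon'$, the gradient terms are absorbed, and for small $\varepsilon'$ we get
\[
\frac{d}{dt}\|h\|^2_{L^2}\leq\Big(\frac1{3t}+C\Big)\|h\|_{L^2}^2+Ct\|E_t\|_{L^2}^2 .
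\]
Hence $\|h\|_{L^2}\lesssim t^{1/4}$, uniformly in $\tau$. Letting $\tau\to0$ along a subsequence gives a flow $\hat g_t$ on $(0,T]$ with the same bounds.

Interpolating with the bound for four derivatives, in $L^2$ and in $L^\infty$, we get
\[
\int\big(|\hat g_t-g_0|+t|\nabla\hat g_t|^2+t|\nabla^2\hat g_t|\big)\lesssim t^{1/8},\qquad
\sqrt t\,|\nabla\hat g_t|+t|\nabla^2\hat g_t|\leq C\sqrt{\varepsilon'},
\]
after decreasing $T$ to at most $\varepsilon'$. In particular, the DeTurck vector field is bounded by $C\sqrt{\varepsilon'/t}$. So the diffeomorphisms $\Psi_t$ for which $\Psi_t^*\hat g_t$ is a Ricci flow converge uniformly to a continuous surjection $\Psi_0$, with $d(\Psi_t,\Psi_0)\leq C\sqrt{\varepsilon't}$.

For small $\varepsilon'$ this Ricci flow has $|\Rm|\leq\varepsilon/t$. For $x\neq y$, it follows that $d(\Psi_tx,\Psi_ty)$ is at least a positive multiple of $t^{C\varepsilon}$, which is much larger than $\sqrt t$. So $\Psi_0$ is injective, and hence a homeomorphism. We transport the smooth structure and the Ricci flow by $\Psi_0$, put $\Phi_t=\Psi_t\circ\Psi_0^{-1}$, and scale once more so that $T=1$. Then (b) and (c) follow from the estimates above, and (a) follows from Shi's estimates.
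\end{proof}

\end{document}
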